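\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\title{On the motive of a cubic fourfold \\ in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand \A {\mathbb A}
\newcommand \C {\mathbb C}
\newcommand \F {\mathbb F}
\newcommand \G {\mathbb G}
\renewcommand \L {\mathbb L}
\renewcommand \O {\mathcal O}
\renewcommand \P {\mathbb P}
\newcommand \Q {\mathbb Q}
\newcommand \Z {\mathbb Z}
\newcommand \h {\mathfrak h}
\newcommand \tr {\mathfrak t}
\newcommand \prim {{\rm prim}}

\DeclareMathOperator \CH {CH}
\DeclareMathOperator \DM {DM}
\DeclareMathOperator \End {End}
\DeclareMathOperator \Gr {Gr}
\DeclareMathOperator \Pic {Pic}
\DeclareMathOperator \Spec {Spec}
\DeclareMathOperator \Sym {Sym}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

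\renewcommand \phi \varphi
\renewcommand \labelenumi {(\alph{enumi})}

\begin{document}

\maketitle

\begin{abstract}
\noindent We show that in characteristic 2, every smooth cubic fourfold has the same transcendental motive as some surface, and becomes rational after one square root is adjoined to its function field. Over $\C$, a very general cubic fourfold has no such surface. We also give a 15-dimensional family of cubic fourfolds in characteristic 2 whose Chow motives are of abelian type, although the generic member has no primitive algebraic classes. In place of the Kuga--Satake variety there appears an abelian variety of dimension 22.
\end{abstract}

\section*{Introduction}

Hassett \cite{hassett} determined which complex cubic fourfolds $Y$ have an associated K3 surface. Addington and Giovenzana \cite{ag} showed that, among cubics containing no plane, these are exactly the ones whose symplectic eightfold is birational to a moduli space of sheaves on a K3 surface. The interest of such surfaces comes from the rationality problem: one expects the transcendental cohomology of a rational cubic fourfold to come from a surface that is blown up in a birational map $\P^4 \dashrightarrow Y$. Katzarkov, Kontsevich, Pantev, and Yu \cite{kkpy} have now shown that the very general cubic is irrational, and Gu\'er\'e \cite{guere} has related the cohomology of a rational one to that of a K3 surface.

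For a very general complex cubic there is no surface at all, K3 or otherwise, with the same transcendental cohomology; compare \cite{bp}. Such a surface would have $p_g=1$, so its minimal model would have $b_2 = 22-8q-K^2 \le 22$. Its transcendental lattice would then have rank at most 21, while that of $Y$ has rank 22.

In this paper we show that the situation in characteristic 2 is quite different. Throughout, $k$ is an algebraically closed field of characteristic 2 and $\ell$ is an odd prime. For a smooth projective variety $X$ of dimension $2m$, we let $T_\ell(X)$ be the orthogonal complement of the algebraic classes in $H^{2m}(X,\Z_\ell(m))/\text{torsion}$. Chow groups and Chow motives have rational coefficients, $\L$ is the Lefschetz motive, and $\tr(S)$ is the transcendental motive of a surface $S$ \cite{kmp}.

\begin{thm} \label{surface}
Let $Y$ be any smooth cubic fourfold over $k$. Then there is a smooth projective surface $S$, possibly disconnected, and a family of lines $P \subset S \times Y$ such that
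\[ [P]_*\colon T_\ell(S) \longrightarrow T_\ell(Y) \]
is an isomorphism for every odd $\ell$, multiplying the intersection pairing by $-2$. Moreover $P$ induces an isomorphism of Chow motives
\[ \h(Y) \cong \bigl(\tr(S) \otimes \L\bigr) \oplus N, \]
where $N$ is a sum of powers of $\L$.
\end{thm}

The surface $S$ parametrizes lines meeting a fixed line $L \subset Y$. Over $\C$ such surfaces are double covers of quintics, and it is known from work of Voisin \cite{voisin}, Izadi \cite{izadi}, and Huybrechts \cite{huybrechts} that the cohomology of $Y$ accounts for the anti-invariant part of their cohomology; the motivic version is in \cite{bp}. The new point is that in characteristic 2 we can choose $L$ so that the quintic is covered by conics, and then the invariant part contributes nothing transcendental. We find $L$ using the alternating three-form attached to a cubic in characteristic 2. For cubic surfaces the same form gives the canonical point studied by Dolgachev and Duncan \cite{dd}.

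Such a line exists in every dimension $n \ge 4$, and it also yields a parametrization.

\begin{thm} \label{insep}
Let $Y$ be a smooth cubic hypersurface of dimension $n \ge 4$ over $k$. Then there is a purely inseparable dominant map $\P^n \dashrightarrow Y$ of degree 2. More precisely, there are linear forms $y_0$ and $y_1$ such that $k(Y)(\sqrt{y_1/y_0})$ is purely transcendental over $k$.
\end{thm}
\noindent Parametrizations of degree 2 are classical. Purely inseparable ones of larger degree are also easy to find, because a Frobenius base change splits any conic bundle. The theorem says that the two properties can be had at once. \bigskip

Next we turn to the Kuga--Satake construction, which predicts that the motive of a cubic fourfold is of abelian type, and hence finite-dimensional in the sense of Kimura \cite{kimura}. The largest complex family for which we know this is the 10-dimensional family of cyclic covers of $\P^4$, treated by Laterveer \cite{laterveer} using the half twists of van Geemen and Izadi \cite{gi}. In characteristic 2 we can treat all cubics that have the Fermat cubic as a hyperplane section, that is, those of the form
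\begin{equation} \label{family} \tag{$*$}
z_0^3 + \dotsb + z_n^3 + w\,Q(z_0,\dotsc,z_n,w) = 0
\end{equation}
for some quadratic form $Q$. Let $\h_\prim(Y)$ denote the primitive part of $\h(Y)$, and let $E$ be the supersingular elliptic curve over $k$.

\begin{thm} \label{abelian}
Let $Y \subset \P^{n+1}$ be a smooth cubic of the form \eqref{family}, with $n \ge 1$.
\begin{enumerate}
\item There is an abelian variety $A$ such that
\begin{align*}
\h_\prim(Y) &\cong \h^1(A) \otimes \L^{(n-1)/2} && \text{if $n$ is odd,} \\
\h_\prim(Y) \otimes \h^1(E) &\cong \h^1(A) \otimes \L^{n/2} && \text{if $n$ is even.}
\end{align*}
The motive of $Y$ is of abelian type, hence finite-dimensional, and the Tate conjecture holds for every model of $Y$ over a finitely generated field.
\item For $n=4$ these cubics depend on 15 moduli, and $\dim A = 22$. For the geometric generic member of the family, $T_\ell(Y)$ has rank 22.
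\item If $X$ is a K3 surface cut out by a quadric on the Fermat cubic threefold, then likewise $\tr(X) \otimes \h^1(E) \cong \h^1(A) \otimes \L$ for some abelian variety $A$.
\end{enumerate}
\end{thm}
\noindent Part (b) shows in particular that Theorem \ref{surface} includes cubics with transcendental lattice of rank 22. The number $\dim A = 22$ may be compared with the complex case, where an abelian variety whose $H^2$ contains the transcendental cohomology of a very general cubic fourfold has dimension at least $2^9$ \cite{gv}.

For the Fermat cubic itself, part (a) goes back to Shioda and Katsura \cite{sk}. Our proof rests on the fact that $z^3 = z \cdot z^2$ is a quadratic function over $\F_2$, so that \eqref{family} can be studied like a pencil of quadrics. The one-variable case of this idea is due to van der Geer and van der Vlugt \cite{vv}, and we use their theorem. \bigskip

These results fall short of deciding whether a general cubic fourfold in characteristic 2 is rational or stably rational, and they say nothing new about complex cubics. We also do not believe that Theorem \ref{abelian} is sharp. The slopes of Frobenius on $H^4_\prim(Y) \otimes H^1(E)$ lie between 2 and 3 as soon as $Y$ is not ordinary, so the generalized Tate conjecture suggests the following.

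\begin{conj}
The conclusion of Theorem \ref{abelian}(a) holds for every smooth cubic fourfold that is not ordinary.
\end{conj}

\section{Proof of Theorems \ref*{surface} and \ref*{insep}}

\subsection{Recollections} \label{recollections}

We will use three facts about Chow motives over $k$.
\begin{enumerate}
\item[(M1)] For smooth projective surfaces $S$ and $S'$, the group of morphisms $\tr(S) \to \tr(S')$ is the quotient of $\CH^2(S \times S')$ by the \emph{degenerate} cycles, those whose components fail to dominate one of the factors. This is compatible with composition \cite[\S7.4]{kmp}. In particular $\tr(S)$ is a birational invariant, and it vanishes if $S$ is dominated by a ruled surface.
\item[(M2)] If a morphism of motives is surjective on Chow groups over every algebraically closed extension of $k$, then it has a right inverse \cite[\S3]{vial}.
\item[(M3)] Motives of abelian type, meaning summands of sums of twisted motives of products of curves, are finite-dimensional. A homologically trivial endomorphism of a finite-dimensional motive is nilpotent \cite{kimura}.
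\end{enumerate}

\begin{lem} \label{discard}
Let $M'$ and $M''$ be motives of abelian type, and let $M$ be a summand of $M' \oplus M''$. If there is no degree in which $M$ and $M''$ both have non-zero cohomology, then $M$ is a summand of $M'$.
\end{lem}
\begin{proof}
The composition $M \to M' \to M$ is the identity on cohomology, so it is an automorphism by (M3).
\end{proof}

\subsection{A special line}

Let $Y \subset \P(V) = \P^{n+1}$ be a smooth cubic with equation $f$. Because the degree is odd, Euler's formula shows that the partial derivatives of $f$ have no common zero in $\P^{n+1}$.

\begin{prop} \label{normal_form}
If $n \ge 4$, then there are coordinates $x_0,x_1,y_0,\dotsc,y_{n-1}$ in which
\begin{equation} \label{equation}
f = y_0 x_0^2 + y_1 x_1^2 + q_0(y)\,x_0 + q_1(y)\,x_1 + c(y),
\end{equation}
where $c$ is a cubic form, and $q_0$ and $q_1$ are non-zero quadratic forms with no common factor.
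\end{prop}
\begin{proof}
In characteristic 2 we have $\partial_v^2 = 0$ for all $v \in V$, so the trilinear form
\[ b(v_1,v_2,v_3) = \partial_{v_1}\partial_{v_2}\partial_{v_3} f \]
is alternating. Let $\mathcal U$ and $\mathcal Q$ be the tautological sub- and quotient bundles on $\Gr(2,V)$. Then $b$ gives a map $\Lambda^2 \mathcal U \to \mathcal Q^\vee$, so the pair $(f,b)$ gives a section of
\[ \Sym^3 \mathcal U^\vee \oplus \mathcal Q^\vee(1). \]
We claim that the top Chern class of this bundle is not zero, so the section must vanish somewhere.

Let $\gamma_m = c_m(\mathcal Q^\vee(1))$ on $\Gr(2,m+2)$. It is a class of dimension $m$, and it is effective because $\mathcal Q^\vee(1) = \Lambda^{m-1}\mathcal Q$ is globally generated. Its restriction to $\Gr(2,m+1)$ is $\sigma_1 \gamma_{m-1}$. Since $\gamma_2 = \sigma_2$ and $\sigma_1$ is ample, we see by induction that $\gamma_m \ne 0$ for all $m \ge 2$. Now
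\[ c_4(\Sym^3 \mathcal U^\vee) = 9\,\sigma_{1,1}(2\sigma_1^2 + \sigma_{1,1}), \]
and $\sigma_{1,1}$ is the class of $\Gr(2,n+1) \subset \Gr(2,n+2)$. So the class we want is the pushforward of
\[ 18\,\sigma_1^3\,\gamma_{n-1} + 9\,\sigma_{1,1}\,\sigma_1\,\gamma_{n-1}. \]
Both terms are effective, and the first is non-zero because $n-1 \ge 3$. This proves the claim. (For $n=4$ the degree is $36+9=45$.)

Thus there is a line $L = \P\langle e_0,e_1 \rangle \subset Y$ with $b(e_0,e_1,-) = 0$. Choose coordinates in which $L$ is given by $y=0$. Then $f$ has no terms of degree 3 in $x_0,x_1$, and no terms $x_0x_1y_j$, so
\[ f = l_0(y)\,x_0^2 + l_1(y)\,x_1^2 + q_0(y)\,x_0 + q_1(y)\,x_1 + c(y). \]
At a point $(x_0:x_1)$ of $L$, the differential of $f$ is $x_0^2 l_0 + x_1^2 l_1$. Because $Y$ is smooth, $l_0$ and $l_1$ are linearly independent, and we can take them to be $y_0$ and $y_1$.

Finally, suppose that $q_0$ and $q_1$ are both multiples of a non-constant form $g$; this includes the case where one of them is zero. The $n+1$ forms $g, \partial f/\partial y_0, \dotsc, \partial f/\partial y_{n-1}$ have a common zero in $\P^{n+1}$. The remaining partials $\partial f/\partial x_i = q_i$ vanish there too, contradicting the smoothness of $Y$.
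\end{proof}

\subsection{Proof of Theorem \ref*{insep}}

In \eqref{equation}, set $y_0 = 1$ and $y_1 = s$, so the equation becomes
\[ x_0^2 + s x_1^2 + q_0 x_0 + q_1 x_1 + c = 0. \]
Because $q_0 \ne 0$, this presents $k(Y)$ as a separable extension of the field $k(x_1,s,y_2,\dotsc,y_{n-1})$, so $s$ is not a square in $k(Y)$. Adjoin $r = \sqrt s$, and put $u = x_0 + r x_1$. Then the equation reads
\[ u^2 + q_0 u + c = (q_1 + r q_0)\,x_1. \]
The coefficient $q_1 + rq_0$ is not zero, because $q_0 \ne 0$ and $r \notin k(Y)$. Thus $x_1$ and $x_0$ are rational functions of the $n$ elements $r, u, y_2, \dotsc, y_{n-1}$. These elements therefore generate $k(Y)(r)$, which has transcendence degree $n$. \qed

\subsection{Proof of Theorem \ref*{surface}}

Now let $n = 4$. Let $\beta\colon Y' \to Y$ be the blow-up of the line $L$, and let $\pi\colon Y' \to \P^3$ be the projection from $L$. The fiber of $\pi$ over a point $y$ is the conic
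\begin{equation} \label{conic}
y_0 x_0^2 + y_1 x_1^2 + (q_0 x_0 + q_1 x_1)z + c z^2 = 0
\end{equation}
in the plane with coordinates $(x_0:x_1:z)$. Put
\[ \delta = y_0 q_1^2 + y_1 q_0^2, \]
which is not zero because $y_1/y_0$ is not a square. Let $D \subset \P^3$ be the quintic surface $\delta = 0$. It contains the locus $\Gamma = \{q_0 = q_1 = 0\}$, which is a curve by Proposition \ref{normal_form}. Thus $D_0 := D \setminus \Gamma$ is dense in $D$.

Where $q_0 \ne 0$, we can put $x = x_0 + (q_1/q_0)x_1$ and rewrite \eqref{conic} as
\[ y_0 x^2 + q_0 xz + cz^2 = (\delta/q_0^2)\,x_1^2. \]
The binary form on the left has distinct roots, and there is a similar expression where $q_1 \ne 0$. So \'etale-locally over $\P^3 \setminus \Gamma$, the conic bundle has the form
\begin{equation} \label{local}
\xi\eta = \delta\,\zeta^2.
\end{equation}
Thus the fibers are smooth over $\P^3 \setminus D$, and are pairs of distinct lines over $D_0$. Because $Y'$ is smooth, $d\delta$ does not vanish along $D_0$.

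Let $S_0 \to D_0$ be the \'etale double cover that parametrizes these lines, let $\iota$ be its involution, and let $P_0 \subset S_0 \times Y'$ be the family of lines. Choose a smooth projective compactification $S$ of $S_0$ on which the map to the variety of lines of $Y$ is regular, and let $P \subset S \times Y$ be the resulting family. If $P'$ is the closure of $P_0$ in $S \times Y'$, then $P = \beta_* \circ P'$ as correspondences.

The next proposition is the reason for our choice of $L$.

\begin{prop} \label{key}
Every component of $D$ is uniruled. Consequently $\iota$ acts on $\tr(S)$ as $-1$.
\end{prop}
\begin{proof}
For $r = (r_0:r_1) \in \P^1$, let $D_r \subset \P^3$ be defined by
\[ r_1^2\, y_0 = r_0^2\, y_1, \qquad r_1\, q_0 = r_0\, q_1. \]
This is a plane or a plane conic. On $D_r$ we have
\[ r_0^2\,\delta = (r_1^2 y_0 + r_0^2 y_1)\,q_0^2 = 0, \qquad r_1^2\,\delta = (r_1^2 y_0 + r_0^2 y_1)\,q_1^2 = 0, \]
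so $D_r \subset D$. Conversely, a point $y \in D_0$ lies on $D_r$ for $r = (q_0(y):q_1(y))$. Thus every point of $D_0$ lies on a line or a smooth conic contained in $D$, which proves the first statement.

By (M1), the transcendental motive of a smooth model $\tilde D$ of $D$ is zero. Up to degenerate cycles, $1+\iota$ is the composition of the graph of $S \dashrightarrow \tilde D$ with its transpose, so it acts as zero on $\tr(S)$.
\end{proof}

\begin{lem} \label{minus_two}
The correspondence $P^t \circ P$ acts on $\tr(S)$ as $-2$.
\end{lem}
\begin{proof}
The projector $1 - \beta^*\beta_*$ on $Y'$ is a sum of exterior products of cycles, so $P^t \circ P$ and $P'^t \circ P'$ differ by a degenerate cycle. By (M1) and Proposition \ref{key}, it is enough to show that $P'^t \circ P'$ restricts to $\iota - 1$ on $S_0 \times S_0$.

For $s \in S_0$, let $L_s \subset Y'$ be the corresponding line. It meets $L_{s'}$ only if $s' = s$ or $s' = \iota s$. So the restricted cycle is supported on the disjoint union of the diagonal and the graph of $\iota$. Its multiplicities at $(s,s)$ and $(s,\iota s)$ are the intersection numbers of $L_s$ with the two branches of $P_0 \to Y'$ near the fiber $L_s \cup L_{\iota s}$.

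In the notation of \eqref{local}, these branches are the smooth divisors $B_1 = \{\xi = \delta = 0\}$ and $B_2 = \{\eta = \delta = 0\}$. Say that $L_s \subset B_1$. Then $L_s$ meets $B_2$ transversely in one point, so $B_2 \cdot L_s = 1$. The sum $B_1 + B_2$ is pulled back from the base, so $B_1 \cdot L_s = -1$.
\end{proof}

It follows that $P\colon \tr(S) \otimes \L \to \h(Y)$ has left inverse $-\frac12 P^t$. We get an orthogonal decomposition
\[ \h(Y) = \bigl(\tr(S) \otimes \L\bigr) \oplus N. \]

\begin{lem} \label{lefschetz}
The motive $N$ is a sum of powers of $\L$.
\end{lem}
\begin{proof}
We list generators for the Chow groups of $Y'$, over any algebraically closed extension of $k$, using the localization sequence. Let $h$ be the pullback of the hyperplane class of $Y$.

Over $\P^3 \setminus D$ we have a smooth conic bundle on whose fibers $h$ has degree 2. Its rational Chow groups are generated by $1$ and $h$ over those of the base, so they are spanned by finitely many classes defined over $k$.

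Over $D_0$ we have a finite surjection $P_0 \to \pi^{-1}(D_0)$, and $P_0$ is a $\P^1$-bundle over $S_0$. So the Chow groups of this part are generated by the restrictions of the classes $P'_*\alpha$ and $h \cdot P'_*\alpha$, with $\alpha \in \CH_*(S)$.

The remaining part $\pi^{-1}(\Gamma)$ has dimension at most 2. Indeed, \eqref{conic} can vanish identically only if $y_0 = y_1 = 0$. If this happened at infinitely many points, then $Y$ would contain the $\P^3$ given by $y_0 = y_1 = 0$, and would be singular.

We also have $\CH_0(Y') = \Q$, by Theorem \ref{insep}. Thus modulo $P'_*\CH_0(S)$, the Chow groups of $Y'$ are generated by finitely many classes together with the images, under correspondences, of $\Pic^0$ of finitely many smooth projective surfaces. Each $\Pic^0$ is the image of a Jacobian under a correspondence. Moreover $\CH_0(S)$ is generated by $\CH_0(\tr(S))$, which maps to zero in $N$, and by cycles on a fixed curve.

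We conclude that there are smooth projective curves $C_i$ over $k$ and a morphism $\bigoplus_i \h(C_i) \otimes \L^{m_i} \to N$ that is surjective on Chow groups over every algebraically closed extension. By (M2), $N$ is a summand of the source. Because $Y$ has no odd cohomology, Lemma \ref{discard} lets us discard the terms $\h^1(C_i) \otimes \L^{m_i}$.
\end{proof}

It remains to compare the lattices. The maps $[P]_*$ and $[P^t]_*$ are adjoint, are defined over $\Z_\ell$, and preserve algebraic classes, so they restrict to maps
\[ T_\ell(S) \longrightarrow T_\ell(Y) \longrightarrow T_\ell(S). \]
By Lemma \ref{minus_two} the composition is $-2$, so the first map multiplies the pairing by $-2$. By Lemma \ref{lefschetz}, $H^4(N)$ is spanned by algebraic classes, so $T_\ell(Y)$ is orthogonal to it, and the first map is surjective after tensoring with $\Q_\ell$. Hence the composition in the other order is also $-2$. Since $\ell$ is odd, both maps are isomorphisms. \qed

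\section{Proof of Theorem \ref*{abelian}}

\subsection{Motives with compact support}

We will cut our varieties into pieces that are not smooth and projective, so we work in the category $\DM_c$ of constructible motives with rational coefficients \cite{cd}. For a variety $p\colon X \to \Spec K$ over an algebraically closed field $K \supset k$, we write $M(X) = p_!\mathbf 1$. Chow motives form a full subcategory of $\DM_c(K)$, and $M(X) = \h(X)$ if $X$ is smooth and projective.

We use the following standard properties, along with base change, the projection formula, and continuity. There is a triangle $M(X \setminus Z) \to M(X) \to M(Z)$ for every closed $Z \subset X$. We have $M(X \times X') = M(X) \otimes M(X')$, and a line bundle over $X$ has motive $M(X) \otimes \L$. Finite universal homeomorphisms induce isomorphisms. If $X' \to X$ is a finite flat surjection of smooth varieties, then $M(X)$ is a summand of $M(X')$. Lastly, from Bondarko's theory of weight structures \cite[\S\S4.3 and 5.2]{bondarko}:
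\begin{enumerate}
\item[(M4)] If a Chow motive lies in the thick subcategory of $\DM_c(k)$ generated by a collection of Chow motives, then it is a summand of a finite direct sum of members of that collection.
\end{enumerate}

Let $\mathcal S_K \subset \DM_c(K)$ be the thick subcategory generated by the motives $\h(E_K) \otimes \L^m$. Because $\End(E)$ has rank 4, we have
\begin{equation} \label{square}
\h^1(E) \otimes \h^1(E) \cong \L^{\oplus 4}
\end{equation}
by (M3), so $\mathcal S_K$ is closed under tensor products. Let $\mathcal C \subset \DM_c(k)$ be the thick subcategory generated by the motives $\h(C) \otimes \h(E) \otimes \L^m$, where $C$ ranges over smooth projective curves. It contains $M(C) \otimes \mathcal S_k$ for every $C$ of dimension at most 1.

\subsection{Artin--Schreier covers of affine space}

Call a polynomial $G \in K[z_1,\dotsc,z_d]$ \emph{weakly quadratic} if it is a linear combination of monomials of the form
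\[ 1, \qquad z_i^{2^a}, \qquad z_i^{2^a} z_j^{2^b}, \]
where we allow $i=j$. This property is preserved if we replace each variable with an additive polynomial plus a constant. Let $V_G$ be the \'etale double cover of $\A^d$ given by
\[ t^2 + t = G(z). \]

\begin{prop} \label{gauss}
If $G$ is weakly quadratic, then $M(V_G) \in \mathcal S_K$.
\end{prop}
\begin{proof}
Write $G \equiv G'$ if $G + G' = H^2 + H$ for some polynomial $H$; in that case $V_G \cong V_{G'}$. In particular we may replace any term of $G$ with its square. We use induction on $d$, the case $d=0$ being trivial. Put $z' = (z_2,\dotsc,z_d)$. For $m$ large we can write
\begin{equation} \label{reduced}
G \equiv z_1 R(z_1) + z_1^{2^m} \sum_{j \ge 2} L_j(z_j) + G'(z'),
\end{equation}
where $R$ and the $L_j$ are additive polynomials in one variable, $\deg R \le 2^m$, and $G'$ is weakly quadratic. \smallskip

First suppose that $R(z) = \sum_{i=0}^e a_i z^{2^i}$ with $e \ge 1$ and $a_e \ne 0$. For any polynomial $v$ in $z'$ we have
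\[ (z_1+v)R(z_1+v) \equiv z_1R(z_1) + z_1^{2^m} B(v) + vR(v), \]
where
\[ B(v) = R(v)^{2^m} + \sum_{i=0}^e (a_i v)^{2^{m-i}}. \]
The polynomial $B$ is additive of degree $2^{m+e}$, so it is not zero.

For each $j \ge 2$, the equation $B(v) = L_j(z)$ defines a one-dimensional subgroup of $\G_a^2$, finite over the $z$-line. The identity component of its reduction is isomorphic to $\G_a$. Thus there are additive polynomials $v_j$ and $\phi_j$ with $\phi_j \ne 0$ and $B \circ v_j = L_j \circ \phi_j$. Now pull back along the finite flat surjection $\A^d \to \A^d$ given by
\[ z_1 \mapsto z_1 + \sum_{j \ge 2} v_j(z_j), \qquad z_j \mapsto \phi_j(z_j) \quad (j \ge 2). \]
The terms that involve both $z_1$ and $z'$ cancel, so $G$ becomes equivalent to $z_1R(z_1) + G''(z')$, with $G''$ weakly quadratic. Adding the $t$-coordinates gives an \'etale double cover
\[ V_{z_1R(z_1)} \times V_{G''} \to V_{z_1R(z_1) + G''}. \]
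Hence $M(V_G)$ is a summand of $M(V_{z_1R(z_1)}) \otimes M(V_{G''})$, and the second factor is in $\mathcal S_K$ by induction.

The first factor is the motive of the curve $t^2 + t = zR(z)$. Van der Geer and van der Vlugt \cite{vv} showed that over a finite field, the smooth compactification of such a curve has supersingular Jacobian. The same follows over $K$ by spreading out, since the Newton polygon is constant on a dense open subset of the base. By \cite[Thm.~4.2]{oort} the Jacobian is then isogenous to a power of $E_K$, so the first factor is in $\mathcal S_K$ as well. \smallskip

Next suppose that $R(z) = a_0 z$, where $a_0$ may be zero. Then \eqref{reduced} gives
\[ G \equiv z_1^{2^m} \alpha(z') + G'(z'), \]
where $\alpha$ is an additive polynomial plus a constant. Up to a finite universal homeomorphism, we may replace $z_1^{2^m}$ with $z_1$. Let $Z \subset \A^{d-1}$ be the reduced zero locus of $\alpha$. It is a finite disjoint union, perhaps empty, of cosets of a smooth connected subgroup of $\G_a^{d-1}$, and such a subgroup is isomorphic to a power of $\G_a$.

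Over $\A^{d-1} \setminus Z$ we can solve for $z_1$, so this part of $V_G$ is $(\A^{d-1} \setminus Z) \times \A^1$, whose motive is in $\mathcal S_K$. Over $Z$ we get $\A^1 \times V_{G'}|_Z$. The restriction of $G'$ to each coset is weakly quadratic, so the motive of this part is in $\mathcal S_K$ by induction.
\end{proof}

\begin{prop} \label{in_C}
If $Y$ is any hypersurface of the form \eqref{family}, smooth or not, then $M(Y) \in \mathcal C$.
\end{prop}
\begin{proof}
The hyperplane section $w=0$ is a Fermat cubic, which is itself of the form \eqref{family}. So by induction on $n$, starting from finite sets, it is enough to treat the affine part $Y_0 = \{G = 0\} \subset \A^{n+1}$, where
\[ G = z_0^3 + \dotsb + z_n^3 + Q(z,1). \]
This polynomial is weakly quadratic. Consider the smooth variety
\[ W = \bigl\{ (u,t,z) \in \A^1 \times \A^1 \times \A^{n+1} \bigm| t^2 + t = u\,G(z) \bigr\} \]
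and its projection $g\colon W \to \A^1$ to the $u$-line. Proposition \ref{gauss} applies to every geometric fiber of $g$.

First we apply it over the algebraic closure of $k(u)$. By continuity, there is a dense open set $U \subset \A^1$ and a finite surjection $C \to U$ from a smooth curve such that the pullback of $g_!\mathbf 1$ to $C$ lies in the thick subcategory of $\DM_c(C)$ generated by pullbacks of objects of $\mathcal S_k$. Pushing forward to $\Spec k$ with compact support, we get $M(W \times_{\A^1} C) \in \mathcal C$. So its summand $M(g^{-1}(U))$ is in $\mathcal C$. The finitely many remaining fibers have motives in $\mathcal S_k$, and thus $M(W) \in \mathcal C$.

Now we project $W$ to $\A^{n+1}$ instead, and take anti-invariants under the involution $t \mapsto t+1$. Where $G \ne 0$ we can solve for $u$, so this part of $W$ is $\{G \ne 0\} \times \A^1$. The involution acts on it by a translation of $\A^1$, so it acts trivially on the motive. The rest of $W$ consists of two copies of $Y_0 \times \A^1$, which are exchanged. Hence the anti-invariant summand of $M(W)$ is $M(Y_0) \otimes \L$, and $M(Y_0) \in \mathcal C$.
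\end{proof}

\subsection{Proof of parts (a) and (c)}

Let $Y$ be smooth. By Proposition \ref{in_C} and (M4), $\h(Y)$ is a summand of a finite sum of motives $\h(C_i) \otimes \h(E) \otimes \L^{m_i}$, so it is of abelian type. The cohomology of $\h_\prim(Y)$ is concentrated in degree $n$. By Lemma \ref{discard} and \eqref{square}, there is therefore a possibly disconnected curve $C$ such that $\h_\prim(Y)$ is a summand of
\[ \h^1(C) \otimes \L^{(n-1)/2} \qquad \text{or} \qquad \h^1(C) \otimes \h^1(E) \otimes \L^{n/2-1}, \]
according to whether $n$ is odd or even. In the even case, \eqref{square} shows that $\h_\prim(Y) \otimes \h^1(E)$ is a summand of $\h^1(C)^{\oplus 4} \otimes \L^{n/2}$. A summand of $\h^1$ of a curve is $\h^1$ of an abelian variety, so we get the isomorphisms in (a).

The Tate conjecture has content only for the primitive cohomology with $n$ even. Given a model over a finitely generated field, we may enlarge the field by a finite extension so that $C$, $E$, and the splitting above are defined over it. The claim then follows from the Tate conjecture for homomorphisms from $E$ to the Jacobian of $C$, which is a theorem of Tate, Zarhin, and Mori \cite[Ch.~XII]{mb}. \bigskip

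For (c), let $X \subset \P^4$ be given by $\sum z_i^3 = Q(z) = 0$, and let $Y \subset \P^5$ be the singular cubic $\sum z_i^3 + wQ(z) = 0$. Projecting from the point $o = (0:\dotsb:0:1)$, we see that
\begin{equation} \label{projection}
Y \setminus \{o\} \;=\; \bigl(\P^4 \setminus \{Q=0\}\bigr) \;\sqcup\; \bigl(\text{a line bundle over } X\bigr),
\end{equation}
with the first piece open. The motive of the first piece is built from powers of $\L$, so Proposition \ref{in_C} gives $\h(X) \in \mathcal C$. Now we argue as before, with $\tr(X)$ in place of $\h_\prim(Y)$.

\subsection{Proof of part (b)}

Let $n=4$. Since $H^4_\prim(Y)$ has dimension 22, part (a) gives $\dim A = 22$. The quadratic forms $Q$ make up an affine space $B$ of dimension 21. The open set $B_0$ where $Y$ is smooth is not empty, as it contains $Q = w^2$.

The three-form of \eqref{family} is $b = w \wedge \omega$, where $\omega$ is the alternating form associated to $Q(z,0)$. For general $Q$ the form $\omega$ has rank 4, and then $w$ is the only linear form dividing $b$, up to scale. So a projective equivalence between two general members of the family preserves the hyperplane $w=0$, and induces a projective automorphism of the Fermat cubic threefold. There are finitely many of these, and the projective transformations that fix a hyperplane of $\P^5$ pointwise form a group of dimension 6, which preserves the family. Thus the number of moduli is $21-6 = 15$.

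Now regard $B_0$ as a variety over $\F_2$, and let $\mathcal V$ be the lisse $\overline\Q_\ell$-sheaf on it with stalks $H^4_\prim(Y)$.

\begin{lem} \label{irreducible}
The sheaf $\mathcal V$ is geometrically irreducible.
\end{lem}
\begin{proof}
For $Q \in B(\F_q)$, let $\nu(Q)$ be the number of zeros of $\sum z_i^3 + Q(z,1)$ in $\F_q^5$. As $Q$ varies, the values of this polynomial at two distinct points are independent and uniformly distributed. So $\nu$ has mean $q^4$ and variance $q^4 - q^3$.

For $Q \in B_0(\F_q)$, let $\tau(Q)$ be the trace of Frobenius on $\mathcal V$. The hyperplane section $w=0$ is a smooth cubic threefold, so the Weil conjectures give
\[ \nu(Q) = q^4 + \tau(Q) + O(q^{3/2}). \]
Thus the average of $\tau^2/q^4$ over $B_0(\F_q)$ is at most $1 + o(1)$. On the other hand $\mathcal V$ is pure of weight 4. By \cite{deligne} and the trace formula it is geometrically semisimple, and the upper limit of these averages is the dimension of its algebra of geometric endomorphisms. Hence that dimension is 1.
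\end{proof}

The algebraic classes in $H^4_\prim$ of the geometric generic member span a subspace that is stable under monodromy. By Lemma \ref{irreducible}, this subspace is either zero, which is what we want, or everything. Suppose that it is everything. Then by specialization, $H^4$ of every smooth member is spanned by algebraic classes.

Consider the pencil $Q = z_0z_1 + \lambda w^2$ over $\F_2$. Its member $Y_1$ at $\lambda = 0$ is
\[ z_0^3 + \dotsb + z_4^3 + w z_0 z_1 = 0, \]
and from the partial derivatives we see that its only singular point is $o$. The general member is smooth, since after rescaling $w$ it specializes to the Fermat cubic as $\lambda \to \infty$. The vanishing cycles of an isolated hypersurface singularity are concentrated in the middle degree \cite{illusie}, so $H^4(Y_1)$ injects into $H^4$ of the geometric generic fiber of the pencil, compatibly with the Galois action. By our supposition, $H^4(Y_1)$ is then pure of weight 4.

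But we can compute $H^4(Y_1)$ from \eqref{projection}. The open piece is $\G_m \times \A^3$, whose compactly supported cohomology lies in degrees 7 and 8. So
\[ H^4(Y_1) \cong H^2(X_1)(-1), \qquad \text{where } X_1 = \Bigl\{ \textstyle\sum z_i^3 = z_0z_1 = 0 \Bigr\} \subset \P^4. \]
The surface $X_1$ consists of two smooth cubic surfaces meeting along a smooth plane cubic. By the Mayer--Vietoris sequence, $H^2(X_1)$ contains $H^1$ of that curve. Thus $H^4(Y_1)$ has a non-zero part of weight 3, a contradiction. \qed

\end{document}
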